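\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\reg}{{\operatorname{reg}}}
\newcommand{\cox}{{\mathsf{h}^\vee}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}

\begin{document}

\title{On the integral representations of fusion rings}
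\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact, simple, simply connected Lie group of type $ADE$, with level $k$ fusion ring $R_k(G)$. We classify the representations of $R_k(G)$ by non-negative integer matrices, for all levels such that $k+\cox$ is a sufficiently large prime. The indecomposable ones are labeled by a subgroup of the center, together with a subgroup of $G$ containing a principal $\SU(2)$. We deduce this from a classification of representations by integer matrices of arbitrary sign, in which complex reflection groups take the place of Weyl groups.
\end{abstract}
\maketitle

\section{Introduction}
A connected graph has all its eigenvalues in the interval $(-2,2)$ if and only if it is a Dynkin diagram of type $ADE$ or, if loops are allowed, a tadpole. Di Francesco-Zuber \cite{dz} and Etingof-Khovanov \cite{ek} recognized this classical fact as the classification of the representations of the fusion rings of $\SU(2)$ by non-negative integer matrices. The corresponding problem for symmetric integer matrices with entries of either sign was solved by McKee-Smyth \cite{ms}.

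Let $G$ be any compact, simple, simply connected Lie group, with dual Coxeter number $\cox$. By the theorem of Freed-Hopkins-Teleman \cite{fht}, the fusion ring $R_k(G)$ is the equivariant $K$-homology of $G$, twisted at the \emph{height} $n=k+\cox$. Meinrenken \cite{me} showed that its basis elements $\chi_\mu$ are the quantizations of conjugacy classes. An \emph{integral representation} of $R_k(G)$ is a module structure on a standard lattice $\Z^X$, such that complex conjugate characters act by transposed matrices. It is a \emph{nimrep} if the matrices of all $\chi_\mu$ are non-negative. In conformal field theory, $X$ is the set of symmetric D-branes, and the module structure is Cardy's condition \cite{bppz,ga1}. The conjugacy classes of $G$ give the regular representation. Further nimreps come from twisted conjugacy classes and from quotients by central subgroups \cite{gg,eg}. The question of finding all nimreps goes back to \cite{dz,ek}. As far as we know, no answer for infinitely many levels has been published for any fixed group other than $\SU(2)$.

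In this paper we answer the question for all groups of type $ADE$, at all sufficiently large prime heights $n=p$. At such a height the fusion ring factors as
\[ R_k(G)=\sR_p(G)\otimes\Z[J],\]
where $J\cong Z(G)$ is the group of simple currents, and $\sR_p(G)$ is the ring of characters of the adjoint group, restricted to the regular elements of order $p$. We will show (Theorem \ref{th:main}) that the indecomposable nimreps are exactly the modules
\begin{equation}\label{eq:list}
\sR_p(H)\otimes\Z[J/K].
\end{equation}
Here $K$ is any subgroup of $J$, and $H$ is a connected subgroup of $G$ containing a principal $\SU(2)$. That is, $H$ is $G$ itself, the fixed group of a diagram automorphism, the principal $\SU(2)$, or $G_2\subset\SU(7)$. For instance, $E_8$ has exactly two indecomposable nimreps at these heights: the regular one, and one of rank $(p-1)/2$. The positivity of the modules \eqref{eq:list} is explained by tilting modules in characteristic $p$.

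Our main result does not involve positivity at all. It classifies the integral representations of $\sR_n(G)$, for $G$ of any type and all $n$ without small prime factors. We will show (Theorem \ref{th:signed}) that the indecomposable ones are the lattices
\begin{equation}\label{eq:anti}
\{f\in\Z[\wh S]\ |\ wf=\eps(w)f\ \text{ for all }w\in W_0\}.
\end{equation}
Here $S$ is a group of $n$-torsion points of the maximal torus containing a regular element, and $W_0$ is a subgroup of the Weyl group preserving $S$. The character $\eps\colon W_0\to\{\pm1\}$ is required to be non-trivial on the stabilizer of each singular point of $S$. Thus every integral representation is governed by a Weyl character formula. The groups $W_0$ need not be Weyl groups. For $G=E_8$, they include the Coxeter group $H_4$ and the complex reflection group $G_{31}$.

Some arithmetic assumption is needed, since the graphs $D_r$ for $\SU(2)$ are not of this form. We do not treat heights with small prime factors, and our lower bound on $p$ comes from a compactness argument and is not explicit.

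The closest earlier work concerns nimreps with additional structure. Gannon \cite{ga2} proved that each $G$ has exceptional commutative algebras in its fusion categories at only finitely many levels. His argument uses the braiding, which is not available for abstract nimreps. The spectral measures of nimreps on the maximal torus were studied by Evans-Pugh \cite{ep}. Our proof combines a theorem of Helson \cite{he} with weak limits of vectors having integer inner products. The latter device appears in the proof of Cohen's idempotent theorem by Amemiya-It\^o \cite{ai}, and is developed systematically by Chevalier-Hrushovski \cite{ch}. The subgroups $H$ were classified by Dynkin \cite{dy}. Their use in characteristic $p$ is also not new; see Ostrik \cite{os} for the principal $\SU(2)$.

{\small\tableofcontents}

\section{Review of the fusion ring}

\subsection{Notation}
Throughout, $G$ is compact, simple and simply connected, with center $Z$, maximal torus $T$ and Weyl group $W$. We put $m=|W|$. Let $\Lambda\subset\ft$ be the integral lattice, $\Lambda^*$ the weight lattice, and $Q\subset\Lambda^*$ the root lattice. The half-sums of positive roots and co-roots are denoted $\rho$ and $\rho^\vee$. An element $t\in T$ is \emph{regular} if $t^\alpha\neq1$ for all roots $\alpha$, and \emph{singular} otherwise. Since $G$ is simply connected, $t$ is regular if and only if its stabilizer in $W$ is trivial.

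We say that a statement holds \emph{for rough $n$} if there is a constant $N$, depending only on $G$, such that it holds for all $n>1$ without prime factors $\le N$. This includes all large primes. We always assume that the prime factors of $n$ exceed $m$. In particular, $n$ is odd and prime to $|Z|=[\Lambda^*:Q]$.

\subsection{The ring $\sR_n(G)$}
Let
\[ V=\{t\in T|\ t^n=1\},\qquad A=\wh V=\Lambda^*/n\Lambda^*=Q/nQ.\]
We regard elements of $\Z[A]$ as functions on $V$. Let $\sR_n(G)$ be the ring of functions on the set $V^\reg$ of regular elements, obtained by restricting virtual characters of $G/Z$. Its complexification is the algebra of all $W$-invariant functions on $V^\reg$.

Let $\Xi_n$ be the set of dominant $\mu\in Q$ with $\la\mu+\rho,\alpha^\vee\ra<n$ for all roots $\alpha$. The $W$-orbits in $A$ correspond to the orbits of the affine Weyl group $W\ltimes nQ$ in $\rho+Q$. Hence all stabilizers are generated by reflections, and the free orbits are represented by the elements $\mu+\rho$ with $\mu\in\Xi_n$. By the Weyl character formula, multiplication by the Weyl denominator identifies $\sR_n(G)$ with the anti-invariant part of $\Z[A]$. Thus the characters $\chi_\mu$, $\mu\in\Xi_n$, form a basis of $\sR_n(G)$. The coefficient of $\chi_\mu$ in the image of a virtual character $\sum_\lambda d_\lambda\chi_\lambda$ is
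\begin{equation}\label{eq:kw}
\sum_{w\in W\ltimes nQ}\det(w)\,d_{w(\mu+\rho)-\rho},
\end{equation}
where $d_\lambda=0$ if $\lambda$ is not dominant.

The element
\[\tau=\exp\big(\tfrac{n+1}{n}\rho^\vee\big)\in V^\reg\]
differs from $\exp(\rho^\vee/n)$ by a central element. Evaluation at $\tau$ is the quantum dimension,
\begin{equation}\label{eq:qdim}
\chi_\mu(\tau)=\prod_{\alpha>0}\frac{\sin(\pi\la\mu+\rho,\alpha^\vee\ra/n)}{\sin(\pi\la\rho,\alpha^\vee\ra/n)}>0,\qquad\mu\in\Xi_n.
\end{equation}

Suppose $G$ has type $ADE$, and let $n=k+\cox$. Then $R_k(G)$ is the quotient of $R(G)$ by the vanishing ideal of the regular elements $t$ with $t^n\in Z$ (see \cite{me}). The basis elements $\chi_{k\omega}$, with $\omega$ zero or minuscule, form a group $J\cong Z$ of \emph{simple currents}. Multiplication by a simple current permutes the basis.

\begin{lemma}\label{lem:factor}
For $G$ of type $ADE$, there is a ring isomorphism $R_k(G)=\sR_n(G)\otimes\Z[J]$ preserving the bases.
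\end{lemma}
\begin{proof}
The set of regular $t$ with $t^n\in Z$ is $Z\times V^\reg$. Hence $R_k(G)$ is graded by $\Lambda^*/Q$, with degree zero part $\sR_n(G)$. The exponent of $Z$ divides $\cox$, so $k$ is prime to $|Z|$. Hence $J$ contains exactly one element of each degree.
\end{proof}

\subsection{Integral representations}
Let $R$ be one of the rings $\sR_n(G)$ or $R_k(G)$.
\begin{definition}
An \emph{integral representation} of $R$ is an $R$-module $M\neq0$, with an inner product admitting a finite orthonormal $\Z$-basis $X$, such that $\la fx,y\ra=\la x,\bar fy\ra$ for all $f\in R$. It is a \emph{nimrep} with basis $X$ if $\la\chi_\mu x,y\ra\ge0$ for all basis elements $\chi_\mu$ and all $x,y\in X$.
\end{definition}
Isomorphisms of integral representations are required to be isometries, so they are given by signed permutation matrices. We call $M$ \emph{indecomposable} if no proper non-empty subset of $X$ spans a submodule. Every $M$ is an orthogonal sum of indecomposable ones.

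For an isomorphism between indecomposable nimreps, the signs at $x$ and $y$ agree whenever some $\la\chi_\mu x,y\ra$ is non-zero. Hence all signs agree. It therefore suffices to classify nimreps up to isomorphism of integral representations.

For $R=\sR_n(G)$, the space $M\otimes\C$ is an orthogonal sum of joint eigenspaces $M_t$, $t\in V^\reg/W$. We write $y_t$ for the components of a vector $y$, and call $t$ an \emph{exponent} if $M_t\ne0$.

\begin{lemma}\label{lem:pf}
The element $\tau$ is an exponent of every nimrep of $\sR_n(G)$.
\end{lemma}
\begin{proof}
By the orthogonality relations on $V$, the function $\sum_{\mu\in\Xi_n}\chi_\mu(\tau)\chi_\mu$ on $V^\reg$ is supported on $W\tau$. By \eqref{eq:qdim}, it acts by a matrix with positive diagonal entries.
\end{proof}

\section{Representations from reflection groups}

\subsection{Reflection data}
\begin{definition}
A \emph{reflection datum} $(S,W_0,\eps)$ consists of a subgroup $S\subset V$, a subgroup $W_0\subset W$ preserving $S$, and a character $\eps\colon W_0\to\{\pm1\}$, such that
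\begin{enumerate}
\item[(i)] $S$ contains a regular element,
\item[(ii)] every singular element of $S$ is fixed by some $w\in W_0$ with $\eps(w)=-1$.
\end{enumerate}
\end{definition}
Let $M(S,W_0,\eps)$ be the lattice \eqref{eq:anti}, with $1/|W_0|$ times the standard inner product of $\Z[\wh S]$. For $a\in A$, put
\[ e_a=\sum_{w\in W_0}\eps(w)\,(wa)|_S\in\Z[\wh S].\]
Then
\begin{equation}\label{eq:gram}
\la e_a,e_b\ra=\sum_{w\in W_0,\ (wa)|_S=b|_S}\eps(w).
\end{equation}

\begin{proposition}\label{prop:standard}
Multiplication of functions makes $M(S,W_0,\eps)$ into an integral representation of $\sR_n(G)$, of rank $|S^\reg|/|W_0|$. The non-zero $e_a$, taken up to sign, form an orthonormal basis. The exponents are the $W$-orbits meeting $S^\reg$.
\end{proposition}
\begin{proof}
Let $K\subset W_0$ be a subgroup. Since $|K|$ is prime to $|S|$, the invariants and co-invariants of $K$ on $S$ are isomorphic. Hence $K$ has the same number of fixed points on $S$ and on $\wh S$. It follows that $S\cong\wh S$ as $W_0$-sets.

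Thus every stabilizer in $\wh S$ is either trivial, or contains an element with $\eps=-1$. Elements of \eqref{eq:anti} have zero coefficients at points of the second kind. This gives the orthonormal basis and the rank.

As functions on $S$, the elements of \eqref{eq:anti} vanish at the singular points, by (ii). Hence multiplication by characters of $G/Z$ descends to $\sR_n(G)$. The remaining assertions follow from Parseval's formula, since the complexification is the space of all $\eps$-equivariant functions on $S$.
\end{proof}

For example, $M(V,W,\det)$ is the regular representation. The following Lemma explains the terminology. For a root $\alpha$, let $S_\alpha=\{t\in S|\ t^\alpha=1\}$.

\begin{lemma}\label{lem:mirror}
Let $(S,W_0,\eps)$ be a reflection datum. For each root $\alpha$ there exists $w_\alpha\in W_0$ with $\eps(w_\alpha)=-1$, fixing $S_\alpha$ pointwise.
\end{lemma}
\begin{proof}
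By (ii), $S_\alpha$ is the union of its subgroups fixed by the various $w$ with $\eps(w)=-1$. There are at most $m$ such subgroups, while every proper subgroup of $S_\alpha$ has index $>m$.
\end{proof}

If $n=p$ is prime, the $w_\alpha$ are pseudo-reflections of the $\F_p$-vector space $S$. They generate a group of order prime to $p$, which therefore lifts to a complex reflection group.

\begin{examples}
Let $n=p$ be a large prime.
\begin{enumerate}
\item Suppose $t\in V^\reg$ and $w(t)=t^{-1}$. The cyclic group generated by $t$, with $W_0=\{1,w\}$ and $\eps(w)=-1$, gives a representation of rank $(p-1)/2$.
\item The Coxeter group $H_4$ embeds in $W(E_8)$. It preserves a 4-dimensional subspace of $\ft$, defined over $\Q(\sqrt5)$, on which the roots of $E_8$ restrict to multiples of the roots of $H_4$ \cite{mp}. For $p\equiv\pm1\bmod5$, reduction modulo $p$ gives a reflection datum with $\eps=\det_S$. The representation of $R_{p-30}(E_8)$ has rank
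\[(p-1)(p-11)(p-19)(p-29)/14400.\]
\item The centralizer of a regular element of $W$, in the sense of Springer \cite{sp}, acts on a regular eigenspace as a complex reflection group. Its mirrors are the intersections with the root hyperplanes \cite{dl}. For a regular element of order $4$ in $W(E_8)$ one obtains $G_{31}$, which is generated by reflections of order $2$. For $p\equiv1\bmod4$, and $\eps=\det_S$, the resulting representation has rank
\[(p-1)(p-13)(p-17)(p-29)/46080.\]
\end{enumerate}
\end{examples}

\subsection{The classification theorem}
\begin{theorem}\label{th:signed}
For rough $n$, the following hold.
\begin{enumerate}
\item[(a)] Every indecomposable integral representation of $\sR_n(G)$ is isomorphic to $M(S,W_0,\eps)$, for some reflection datum.
\item[(b)] The representations $M(S,W_0,\eps)$ are indecomposable. Two of them are isomorphic if and only if the reflection data are $W$-conjugate.
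\item[(c)] If $W_0$ is the full normalizer of $S$ in $W$, and $S^{W_0}=\{1\}$, then the only automorphisms of $M(S,W_0,\eps)$ are $\pm1$.
\end{enumerate}
\end{theorem}
The proof occupies the next Section. The idea is to realize $M$ as the $W$-invariant part of a representation of $A\rtimes W$, and to show that for $n\to\infty$ the latter becomes a signed permutation representation.

\section{Proof of Theorem \ref{th:signed}}

\subsection{Folding maps}
For $a\in A$, let $c_a(t)=\sum_{w\in W}t^{wa}$. These functions separate the $W$-orbits in $V$. Their restrictions to $V^\reg$ lie in $\sR_n(G)$, and span it over $\Q$. Given an integral representation $M$, let $C_a$ be the operator by which $c_a$ acts. Let $\cG=A\rtimes W$, and write $U_a$ for $a\in A$ regarded as an element of $\cG$.

A \emph{folding map} for $M$ is a non-zero map $\phi\colon A\to M$ with
\begin{align}
C_b\,\phi(a)&=\sum_{w\in W}\phi(a+wb),\label{eq:f1}\\
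\la\phi(a),\phi(b)\ra&=\sum_{w\in W}\eps(U_{wa-b}\,w)\label{eq:f2}
\end{align}
for all $a,b\in A$. Here $\eps$ is a $\{\pm1\}$-valued character of some subgroup $\Gamma\subset\cG$, extended by zero to $\cG$. For $M(S,W_0,\eps)$, the map $a\mapsto e_a$ is a folding map, with $\Gamma=S^\perp\rtimes W_0$.

\begin{lemma}\label{lem:fold}
If an indecomposable integral representation $M$ admits a folding map, then $M\cong M(S,W_0,\eps)$ for some reflection datum.
\end{lemma}
\begin{proof}
Let $A_0=\Gamma\cap A$, and let $W_0$ be the image of $\Gamma$ in $W$. Then $\Gamma/A_0$ is the graph of a cocycle $W_0\to A/A_0$. This is a coboundary, since the orders are coprime. Replacing $\phi$ with a translate conjugates $(\Gamma,\eps)$ by an element of $A$. We may therefore assume $\Gamma=A_0\rtimes W_0$. Since $A_0$ has odd order, $\eps$ is a character of $W_0$.

Let $S\subset V$ be the annihilator of $A_0$, and define $e_a\in\Z[\wh S]$ as before. Equations \eqref{eq:gram} and \eqref{eq:f2} show that $e_a\mapsto\phi(a)$ extends to an isometric embedding of the span of the $e_a$ into $M$. Since $c_be_a=\sum_we_{a+wb}$, Equation \eqref{eq:f1} shows that it intertwines $c_b$ with $C_b$.

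The complex span of the $e_a$ is the space of $\eps$-equivariant functions on $S$. Suppose $\eps$ is trivial on the stabilizer of $t\in S$. Then this space contains a non-zero function supported on $W_0t$, which is a joint eigenvector with eigenvalues $c_b(t)$. Hence $t$ is an exponent of $M$, and in particular it is regular. This proves (ii). Condition (i) follows since $\phi\ne0$.

By Proposition \ref{prop:standard}, the image of the embedding is a submodule spanned by unit vectors, that is, by a subset of $X$. Since $M$ is indecomposable, the image is all of $M$.
\end{proof}

\subsection{The Hilbert space of an integral representation}
The integer matrices $C_a$ of an integral representation have the following properties:
\begin{enumerate}
\item[(C1)] $\|C_ax\|\le m$ for all $x\in X$,
\item[(C2)] $C_0=m$, $\ C_{wa}=C_a$, $\ C_{-a}=C_a^\top$, $\ C_aC_b=\sum_wC_{a+wb}$,
\item[(C3)] the kernel $\la C_{a-b}x,y\ra$ on $A\times X$ is positive semi-definite.
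\end{enumerate}
The first holds since $|c_a|\le m$, and the second since the $c_a$ satisfy the same identities. The third follows from
\begin{equation}\label{eq:psd}
\sum_{r,s}\la C_{a_r-a_s}y_r,y_s\ra=\sum_{t\in V^\reg/W}\ \sum_{w\in W}\Big\|\sum_rt^{wa_r}(y_r)_t\Big\|^2
\end{equation}
for $a_r\in A$ and $y_r\in M\otimes\R$.

More generally, let $A$ be any abelian group with a $W$-action, $X$ any set, and $C_a$ integer matrices satisfying (C1)--(C3). By (C3) there is a real Hilbert space $\cH$, densely spanned by vectors $[a,x]$ with
\[\la[a,x],[b,y]\ra=\la C_{a-b}x,y\ra.\]
We extend $[a,x]$ linearly in $x$. The group $\cG=A\rtimes W$ acts orthogonally, by $U_b[a,x]=[a+b,x]$ and $w[a,x]=[wa,x]$. The vectors $[0,x]$ are $W$-invariant, pairwise orthogonal, and of square norm $m$. Taking inner products with $[b,y]$, one finds from (C2) that
\begin{equation}\label{eq:sum}
\sum_w[wa,x]=[0,C_ax].
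\end{equation}
It follows that
\begin{equation}\label{eq:key}
\sum_{w\in W}wv=\sum_{x\in X}\la v,[0,x]\ra\,[0,x],\qquad v\in\cH.
\end{equation}
Indeed, both sides are continuous in $v$, and they agree for $v=[a,y]$ by \eqref{eq:sum}.

Let $\cL\subset\cH$ be the closure, in the weak topology, of the subgroup generated by all $[a,x]$. It is a $\cG$-invariant subgroup. For fixed $v'$ the condition $\la v,v'\ra\in\Z$ is weakly closed in $v$. Applying this to one variable at a time, we see that
\[\la\cL,\cL\ra\subset\Z.\]

For $b\in A$, let $E_b$ be the orthogonal projection onto the closed span of the vectors that are periodic under $U_b$. These projections commute with each other and with $A$.

\begin{lemma}\label{lem:helson}
Let $v\in\cL$ and $b\in A$. Then $E_bv$ lies in $\cL$ and is periodic under $U_b$. Furthermore, $U_{jb}(v-E_bv)\to0$ weakly for $|j|\to\infty$.
\end{lemma}
\begin{proof}
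Helson's theorem \cite{he} (see also \cite[Section 3.1]{ru}) states that if the Fourier coefficients of a finite measure on the circle are integers, then they agree with a periodic sequence up to finitely many exceptions. It applies to the spectral measure of $v$ for the operator $U_b$. Hence this measure is the sum of a measure on the $d$-th roots of unity, for some $d$, and an absolutely continuous measure.

The two summands are the spectral measures of $E_bv$ and $v-E_bv$. Thus $E_bv$ is fixed by $U_{db}$, and the weak convergence follows from the Riemann-Lebesgue lemma. Finally, $E_bv$ is the weak limit of the vectors $U_{jdb}v\in\cL$.
\end{proof}

\subsection{Passing to the limit}
Consider a sequence of integers $n_i$ whose least prime factors tend to infinity, and integral representations $M_i=\Z^{X_i}$ of $\sR_{n_i}(G)$. Write $A_i$, $\cG_i$, $\cH_i$ for the associated objects. Fix a non-principal ultrafilter on the index set; `almost all $i$' will refer to this ultrafilter.

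From now on, $A$ and $X$ denote the ultraproducts of the $A_i$ and $X_i$. For $a=(a_i)$, $x=(x_i)$, $y=(y_i)$, the integers $\la C_{a_i}x_i,y_i\ra$ are bounded. We define $\la C_ax,y\ra$ to be their common value for almost all $i$. By (C1), each column has at most $m^2$ non-zero entries. Hence the properties (C1)--(C3) carry over to the limit, and we obtain a Hilbert space $\cH$ with a subgroup $\cL$.

\begin{proposition}\label{prop:unit}
The group $\cL$ contains a unit vector.
\end{proposition}
\begin{proof}
{\bf Step 1.} Choose $x_i\in X_i$, and $t_i$ with $(x_i)_{t_i}\ne0$. Since $t_i$ is regular, the character $a\mapsto t_i^{a-wa}$ of $A_i$ is non-trivial for each $w\ne1$. Its kernel has index $>m$. Hence there exists $a_i\in A_i$ with
\[ t_i^{a_i-wa_i}\ne1\quad\text{for all }w\ne1.\]
Put $x=(x_i)$, $a=(a_i)$, $b_w=a-wa$, and let
\[\Pi=\prod_{w\ne1}(1-E_{b_w}).\]
This is an orthogonal projection, and it preserves $\cL$ by Lemma \ref{lem:helson}.

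We claim that $v=\Pi[0,x]$ is non-zero. Suppose $v=0$, and expand $1=\prod_{w\neq1}\big((1-E_{b_w})+E_{b_w}\big)$. This writes $[0,x]$ as a finite sum of vectors, each periodic under some $U_{b_w}$. Hence there exists $d\ge1$ with
\[\prod_{w\ne1}(1-U_{db_w})\,[0,x]=0.\]
The square norm of the left side is a finite integer combination of matrix entries. Hence the same equation holds in $\cH_i$ for almost all $i$. By \eqref{eq:psd}, this gives $t_i^{d(a_i-wa_i)}=1$ for some $w\ne1$. That is impossible once $d$ is prime to $n_i$, and the claim follows.

{\bf Step 2.} For $j\in\Z$ and $w\in W$, let
\[ w_j=U_{ja}\,w\,U_{ja}^{-1}=U_{jb_w}w.\]
Suppose $v'\in\cL$ lies in the range of $\Pi$, and $w\ne1$. By Lemma \ref{lem:helson}, the integers $\la w_jv',v'\ra=\la wv',U_{-jb_w}v'\ra$ tend to zero. Hence
\begin{equation}\label{eq:orth}
\text{for large $j$, the vectors $w_jv'$, $w\in W$, are pairwise orthogonal.}
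\end{equation}
Conjugating \eqref{eq:key} by $U_{ja}$, and using \eqref{eq:orth} for $v'=v$, we obtain
\[\sum_{y\in X}\la v,[ja,y]\ra^2=\sum_w\la w_jv,v\ra=\|v\|^2>0\]
for large $j$. We may therefore choose $z_j=[ja,y_j]$ with $|\la v,z_j\ra|\ge1$. Passing to a subsequence, the $z_j$ converge weakly to some $z\in\cL$. Put $u=\Pi z\in\cL$. Since $\la v,u\ra=\la v,z\ra\ne0$, we have $u\ne0$.

{\bf Step 3.} The integers $\la z_j,u\ra$ converge to $\la z,\Pi z\ra=\|u\|^2$. Each $z_j$ is invariant under all $w_j$. Thus, for large $j$ in the subsequence,
\[\la z_j,w_ju\ra=\|u\|^2\quad\text{for all }w\in W.\]
By \eqref{eq:orth}, the $m$ vectors $w_ju$ are pairwise orthogonal. Bessel's inequality gives
\[ m=\|z_j\|^2\ge m\,\|u\|^2.\]
Since $\|u\|^2$ is a positive integer, it equals $1$.
\end{proof}

\subsection{Proof of (a)}
Suppose (a) fails, and take the $M_i$ to be counterexamples. Let $u\in\cL$ be a unit vector. For $g\in\cG$, the integer $\eps(g)=\la gu,u\ra$ vanishes unless $gu=\pm u$. Thus $\eps$ is a character of the stabilizer $\Gamma$ of the line $\Z u$, extended by zero. Define
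\[\phi(a)=\sum_{x\in X}\la U_au,[0,x]\ra\,x.\]
Equation \eqref{eq:key} gives
\[\la\phi(a),\phi(b)\ra=\sum_w\la wU_au,U_bu\ra,\]
which is \eqref{eq:f2}. In particular, $\phi(a)$ has at most $m$ non-zero coordinates. Equation \eqref{eq:sum} gives
\[\la C_b\phi(a),y\ra=\la U_au,[0,C_{-b}y]\ra=\sum_w\la U_{a+wb}u,[0,y]\ra,\]
which is \eqref{eq:f1}. Also $\phi\ne0$, since the vectors $[a,x]$ span a dense subspace.

It remains to return to finite heights. Choose a finite rational combination $u'$ of vectors $[a,x]$, with $\|u-u'\|<1/(10m)$. For all $g,a,x$, the numbers $\eps(g)$ and $\la\phi(a),x\ra$ are the nearest integers to
\[\la gu',u'\ra\quad\text{and}\quad\la U_au',[0,x]\ra.\]
The vector $u'$ is represented by a sequence $u_i'\in\cH_i$. Define $\eps_i\colon\cG_i\to\Z$ and $\phi_i\colon A_i\to M_i$ by applying the same rounding to $u_i'$. Their ultraproducts are $\eps$ and $\phi$.

For almost all $i$, every $\phi_i(a_i)$ has at most $m$ non-zero coordinates. Otherwise, a choice of $a_i$ and of $m+1$ such coordinates for each $i$ would contradict the bound for $\phi$. In the same way, each of the following holds for almost all $i$: the map $\phi_i$ is non-zero, $\eps_i$ is a character of a subgroup extended by zero, and \eqref{eq:f1}, \eqref{eq:f2} are satisfied. Indeed, each of these conditions involves a bounded number of terms, so a sequence of violations would give a violation in the limit.

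Hence almost all $M_i$ admit a folding map. By Lemma \ref{lem:fold}, they are not counterexamples.\qed

\subsection{Proof of (b) and (c)}
Conjugate reflection data clearly give isomorphic representations. For the remaining assertions we again consider a sequence of counterexamples, now of the form $M_i=M(S_i,W_{0,i},\eps_i)$.

Let $(\Gamma,\eps)$ be the ultraproduct of the pairs $(S_i^\perp\rtimes W_{0,i},\eps_i)$. Let $\cH'$ be the real Hilbert space of the representation of $\cG$ induced from $\eps$. It has an orthonormal basis consisting of translates $gu_0$ of a vector $u_0$, with $\la gu_0,u_0\ra=\eps(g)$. The basis vectors $x\in X$ are of the form $\pm e_a$. By \eqref{eq:f1} and \eqref{eq:f2},
\[\Big\la U_b\sum_wwU_au_0,\ \sum_wwU_{a'}u_0\Big\ra=\sum_w\la e_{a+wb},e_{a'}\ra=\la C_be_a,e_{a'}\ra.\]
Hence $[b,e_a]\mapsto U_b\sum_wwU_au_0$ defines a $\cG$-equivariant isometric embedding $\cH\to\cH'$.

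The vectors with integer coordinates form a weakly closed subgroup of $\cH'$, which therefore contains $\cL$. By Proposition \ref{prop:unit}, $\cL$ contains one of the vectors $\pm gu_0$, and so it contains all of them. We conclude that $\cH=\cH'$, and that \emph{the unit vectors of $\cL$ are exactly the vectors $\pm gu_0$}.

Non-trivial decompositions of the $M_i$ would give an orthogonal decomposition $\cL=\cL_1\oplus\cL_2$ into non-zero invariant subgroups. The unit vector $u_0$ would lie in one summand. This is impossible, since its translates span a dense subspace of $\cH$.

Isomorphisms $M_i\to M_i'$ with a second sequence of this form give a $\cG$-equivariant isometry $\theta\colon\cL\to\cL'$. Then $\theta u_0=\pm gu_0'$ for some $g=U_aw$, so $g$ conjugates $(\Gamma',\eps')$ to $(\Gamma,\eps)$. Hence $w$ conjugates the reflection data for almost all $i$. This proves (b).

Under the assumptions of (c), the group $S^\perp\rtimes W_0$ is its own normalizer. Indeed, if $U_aw$ normalizes it, then $w$ preserves $S$, so $w\in W_0$. Thus $a|_S$ is $W_0$-invariant, and hence trivial. For a sequence of automorphisms, we conclude that $g\in\Gamma$. Therefore $\theta=\pm1$, and almost all of the automorphisms are $\pm1$.\qed

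\section{Classification of nimreps}

\subsection{Principal subgroups}
Let $\alpha_i$ be the simple roots, and $\ft_+$ the closed Weyl chamber. For a set $I$ of vertices of the Dynkin diagram, let $W_I$ be the subgroup generated by the corresponding reflections, with longest element $w_I$. The sum of the positive co-roots supported on $I$ is
\[ h_I=\rho^\vee-w_I\rho^\vee=\sum_{i\in I}r_i\,\alpha_i^\vee.\]
\begin{definition}
A partition of the vertices is \emph{principal} if, for any two blocks $I,I'$, the number $\la\alpha_i,h_{I'}\ra$ is the same for all $i\in I$.
\end{definition}

Given a principal partition, let $\fs$ be the span of the $h_I$. By a dimension count, $\fs$ is the space of all $\xi\in\ft$ for which $\la\alpha_i,\xi\ra$ is constant on each block. In particular $\rho^\vee\in\fs$. Let $\beta_I=\alpha_i|_\fs$ for $i\in I$. Then $w_I$ acts on $\fs$ as the orthogonal reflection $\xi\mapsto\xi-\la\beta_I,\xi\ra h_I$. Hence $\la\beta_I,h_{I'}\ra$ is an indecomposable Cartan matrix of finite type.

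In terms of Chevalley generators $\mathsf{e}_i,\mathsf{f}_i$, the elements
\[\sum_{i\in I}\sqrt{r_i}\,\mathsf{e}_i,\qquad h_I,\qquad\sum_{i\in I}\sqrt{r_i}\,\mathsf{f}_i\]
satisfy the Chevalley relations for this Cartan matrix. The Serre relations follow from $\mathfrak{sl}_2$-theory. We obtain a homomorphism $H\to G$ with finite kernel, where $H$ is compact, simple and simply connected, with Cartan subalgebra $\fs$ and simple roots $\beta_I$. It takes a principal $\SU(2)$ of $H$ to one of $G$. We refer to $H$ as the \emph{principal subgroup} defined by the partition.

\begin{lemma}\label{lem:principal}
A subspace $\fs\subset\ft$ containing $\rho^\vee$ comes from a principal partition if and only if, for every root $\alpha$, some element of $W$ preserves $\fs$ and acts on it as the reflection in $\fs\cap\ker\alpha$. In this case, these elements generate the normalizer $W_\fs$ of $\fs$, which is the Weyl group of $H$.
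\end{lemma}
\begin{proof}
Suppose $\fs$ comes from a principal partition. The open Weyl chamber of $H$ lies in the interior of $\ft_+$. Hence no root of $G$ vanishes at any point of an open chamber of $H$. Thus each $\fs\cap\ker\alpha$ is a root hyperplane of $H$.

Conversely, suppose the reflections exist. The group $W_\fs$ acts freely on the chambers cut out in $\fs$ by the root hyperplanes, while the subgroup generated by the reflections acts transitively. Hence the two groups coincide. The hyperplanes intersect in $\{0\}$, so the chamber $\fs\cap\ft_+$ is a simplicial cone with $\dim\fs$ walls.

For each wall, let $I$ be the set of simple roots vanishing on it. These sets are non-empty and disjoint. The reflection in the wall lies in $W_I$, and takes $\rho^\vee$ to a point where all $\alpha_i$, $i\in I$, are negative. Hence it equals $w_I$. Thus the $h_I$ lie in $\fs$, and they form a basis. Since $\rho^\vee\in\fs$, the sets $I$ cover the diagram. The roots $\alpha_i$, $i\in I$, are proportional on $\fs$ and equal to $1$ at $\rho^\vee$. Hence they agree on $\fs$, and the partition is principal.
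\end{proof}

The following list agrees with Dynkin's \cite{dy}. We include a proof, since we need the exact number of partitions.

\begin{lemma}\label{lem:list}
For $G$ of type $ADE$, the principal partitions are the partition with one block, the partitions into orbits of a group of diagram automorphisms, and the partition $\{1,3,4,6\},\{2,5\}$ of $A_6$.
\end{lemma}
\begin{proof}
These partitions are clearly principal. Conversely, consider a principal partition with at least two blocks. For $I\neq I'$, the number $b_{II'}=-\la\beta_I,h_{I'}\ra$ is the sum of the $r_j$ over the neighbors $j\in I'$ of any given $i\in I$. If the blocks are adjacent, then every vertex of one has a neighbor in the other, and $b_{II'}b_{I'I}\le3$. Hence all $r_i\le3$. A connected diagram with three or more vertices has some $r_i\ge4$. So the components of the blocks have type $A_1$ (with $r_i=1$) or $A_2$ (with $r_i=2$).

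Suppose no block has components of both types. Then the number of neighbors in $I'$ of a vertex in $I$ depends only on $I,I'$, also for $I=I'$. Since the diagram is a tree, any two vertices of one block are related by a block-preserving automorphism, constructed by matching neighbors step by step. Hence the partition is an orbit partition.

Suppose $I$ has components of both types, and let $I'$ be adjacent to $I$. Then $b_{I'I}\ge2$ and $b_{II'}=1$. The diagram of $H$ has at most one multiple edge. Hence $I'$ is the only block adjacent to $I$, the blocks other than $I$ contain no edges, and all other adjacent pairs are joined by perfect matchings. Thus each component of the complement of $I$ meets $I'$ exactly once. It follows that $I\cup I'$ is connected.

Every vertex of $I$ has exactly one neighbor in $I'$. Take an $A_2$-component of $I$, together with its two neighbors in $I'$. If $b_{I'I}=2$, these four vertices exhaust $I\cup I'$, contrary to the assumption on $I$. Hence $b_{I'I}=3$, so there are only two blocks. Each of the two neighbors is joined to one further vertex, which is isolated in $I$. This is the given partition of $A_6$.
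\end{proof}

\subsection{Nimreps of $\sR_n(G)$}
Let $H$ be a principal subgroup, and $S=V\cap\exp\fs$. By Lemma \ref{lem:principal}, every root of $G$ restricts to a non-zero integer multiple of a root of $H$. Hence, for rough $n$, the group $S$ is identified with the $n$-torsion of the maximal torus of $H$, and its regular elements for $G$ and $H$ coincide. Thus $(S,W_\fs,\det_\fs)$ is a reflection datum, and
\[ M(S,W_\fs,{\det}_\fs)=\sR_n(H),\]
with $\sR_n(G)$ acting by restriction of characters.

\begin{theorem}\label{th:nim}
Let $G$ be of any type. For rough $n$, the following hold.
\begin{enumerate}
\item[(a)] The indecomposable integral representations of $\sR_n(G)$ having $\tau$ as an exponent are the modules $\sR_n(H)$, one for each principal partition. They are pairwise non-isomorphic, and their only automorphisms are $\pm1$. Every indecomposable nimrep is among them.
\item[(b)] If $n=p$ is prime, each $\sR_p(H)$ is a nimrep.
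\end{enumerate}
\end{theorem}
\begin{proof}
(a) By Theorem \ref{th:signed} and Lemma \ref{lem:pf}, we have to determine the reflection data with $\tau\in S$. Write $V$ additively as $\Lambda/n\Lambda$, so that roots become homomorphisms $V\to\Z/n$. Then $\tau$ is a unit multiple of the class of $2\rho^\vee$.

Let $\fs$ be the real span of $W_0\rho^\vee$. There are only finitely many possibilities for $(W_0,\fs)$. Hence the following statements hold for rough $n$. The image $S_0$ of $\Lambda\cap\fs$ in $V$ is generated by $W_0\tau$. The image of $\Lambda\cap\fs^\perp$ is a complement to $S_0$. Finally, each $\alpha(\tau)$ is a unit, and $(1-w)\tau$ has order $n$ for $w\ne1$. In particular
\[ S=S_0\oplus S_1\]
with a $W_0$-invariant subgroup $S_1$.

For each root $\alpha$ we have $S=\Z\tau\oplus S_\alpha$. Hence the element $w_\alpha$ from Lemma \ref{lem:mirror} satisfies
\begin{equation}\label{eq:refl}
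\alpha(\tau)\,(1-w_\alpha)s=\alpha(s)\,(1-w_\alpha)\tau,\qquad s\in S.
\end{equation}
For $s\in S_1$, the left side lies in $S_1$ and the right side in $S_0$. Both must vanish, so $\alpha(s)=0$. Since this holds for all roots, and $V\cap Z$ is trivial, we conclude $S=S_0$.

Now apply \eqref{eq:refl} to a fixed basis of $\Lambda\cap\fs$. We obtain congruences modulo $n\Lambda$,
\[\la\alpha,\rho^\vee\ra\,(1-w_\alpha)\lambda\equiv\la\alpha,\lambda\ra\,(1-w_\alpha)\rho^\vee,\]
in which both sides range over a finite set independent of $n$. For large $n$ they are equalities. Thus $w_\alpha$ fixes $\fs\cap\ker\alpha$ pointwise. Since it moves $\rho^\vee$, it acts on $\fs$ as a reflection. By Lemma \ref{lem:principal}, $\fs$ comes from a principal partition, and the $w_\alpha$ generate $W_\fs$. Hence $W_0=W_\fs$ and $\eps=\det_\fs$.

Suppose $w\in W$ takes the group $S$ for $\fs$ to the group $S'$ for a second such subspace $\fs'$. For rough $n$, this implies $w\fs=\fs'$. There exists $w'\in W_{\fs'}$ with $w'w\rho^\vee\in\ft_+$, and then $w'w=1$. Hence $\fs=\fs'$ and $w\in W_\fs$. Also, $W_\fs$ has no non-zero fixed vectors in $S$, by \eqref{eq:refl}. The remaining assertions now follow from Theorem \ref{th:signed}(b),(c).

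(b) For large $p$, the homomorphism $H\to G$ reduces to a homomorphism of the corresponding simply connected algebraic groups over $\overline{\F}_p$, with the same map of weight lattices. We use the following facts about tilting modules for such groups; see \cite[Part II, Chapters 6 and E]{ja} and \cite{gm,ap}.
\begin{enumerate}
\item[(T1)] Tensor products and direct summands of tilting modules are tilting.
\item[(T2)] The Weyl modules with highest weight in the lowest alcove are simple and tilting. A module whose composition factors are all of this kind is their direct sum.
\item[(T3)] For $\mu$ in the lowest alcove, the number of direct summands with character $\chi_\mu$ in a tilting module with character $\sum d_\lambda\chi_\lambda$ is given by \eqref{eq:kw}.
\end{enumerate}
For large $p$, (T2) shows that the fundamental Weyl modules of $G$ are tilting, and so are their restrictions to $H$. For $\mu\in\Xi_p$, the Weyl module of highest weight $\mu$ is the indecomposable tilting module of that weight. It is therefore a summand of a tensor product of fundamental modules. By (T1), its restriction to $H$ is tilting.

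Hence, for any basis element $\chi^H_\nu$ of $\sR_p(H)$, the product $\chi_\mu|_H\cdot\chi^H_\nu$ is the character of a tilting module for $H$. By (T3), its coefficients in $\sR_p(H)$ are non-negative.
\end{proof}

\subsection{Nimreps of the fusion ring}
\begin{theorem}\label{th:main}
Let $G$ be of type $ADE$, and let $k+\cox=p$ be a sufficiently large prime. Then the indecomposable nimreps of $R_k(G)$ are exactly the modules
\[\sR_p(H)\otimes\Z[J/K],\]
where $H$ is the subgroup defined by a principal partition and $K$ is a subgroup of $J$. They are pairwise non-isomorphic. Their number is $P(G)$ times the number of subgroups of $Z$, where
\[
P(G)=\begin{cases}
1&\text{ for }A_1,\\
2&\text{ for }A_2,\ E_7,\ E_8,\\
4&\text{ for }A_6,\\
6&\text{ for }D_4,\\
3&\text{ otherwise.}
\end{cases}
\]
\end{theorem}
\begin{proof}
The given modules are indecomposable nimreps, by Lemma \ref{lem:factor} and Theorem \ref{th:nim}.

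Conversely, let $M$ be an indecomposable nimrep. The group $J$ acts by non-negative orthogonal matrices, hence by permutations of $X$. It permutes the indecomposable $\sR_p(G)$-summands of $M$ transitively. Let $M'$ be one of these summands, with stabilizer $K$. By Theorem \ref{th:nim}, $M'\cong\sR_p(H)$, and $K$ acts trivially on $M'$. Hence $M\cong M'\otimes\Z[J/K]$.

The partition is determined by $M'$, and $K$ is the kernel of the $J$-action. The values of $P(G)$ are read off from Lemma \ref{lem:list}.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item For $\SU(2)$, the two nimreps are the graph $A_{p-1}$ and the tadpole. For $\SU(3)$, the four nimreps are the graphs $\mathcal{A},\mathcal{D},\mathcal{A}^*,\mathcal{D}^*$ of \cite{bppz}.
\item At large prime heights, positivity is a spectral condition. By Theorem \ref{th:nim}, an indecomposable integral representation of $\sR_p(G)$ can be made non-negative by changing signs of basis vectors if and only if the quantum dimension is one of its joint eigenvalues.
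\item For composite rough heights $n$, the same proof shows that every indecomposable nimrep of $R_k(G)$ is one of the modules $\sR_n(H)\otimes\Z[J/K]$. These heights have positive density. We do not know whether all of these modules are non-negative, since the proof of Theorem \ref{th:nim}(b) requires a field of characteristic $n$.
\end{enumerate}
\end{remarks}

\end{document}
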